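\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{introproposition}{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\End}{End}

\title{Cuspidal curves on abelian surfaces and eightfolds of geometric origin
in Shimura varieties of type $E_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The exceptional domain of type $E_6$ has dimension $16$ and carries a variation of Hodge structure with Hodge numbers $(1,16,10)$. We realize this variation along an eight-dimensional submanifold, with monodromy $E_6$, in the second cohomology of a family of smooth projective surfaces. As a corollary, infinitely many Shimura varieties of type $E_6$ contain Hodge generic eightfolds of geometric origin. The surfaces are cyclic covers of abelian surfaces, branched along curves with fifteen cusps.
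\end{abstract}

\section{Introduction}

We work over $\CC$. Let $D$ be the $16$-dimensional bounded symmetric domain of type $E_6$. It carries a homogeneous complex variation of Hodge structure with Hodge numbers $(1,16,10)$, analogous to those studied by Gross on tube domains \cite{Gr,SZ,FL}. Deligne proposed that Shimura varieties should parametrize motives \cite{De79}. For type $E_6$ these motives cannot come from abelian varieties \cite[1.3]{De79}. The problem is therefore to find algebraic varieties whose cohomology contains this variation with its full monodromy group, over as large a part of $D$ as possible.

Local systems of geometric origin with exceptional monodromy were constructed by Dettweiler and Reiter for $G_2$ \cite{DR} and by Yun for $E_7$ and $E_8$ \cite{Yu}. Galois representations of type $E_6$ were found in cohomology in \cite{BCE}. The closest work to ours is that of Kr\"amer, Litt and Maculan \cite{KLiM}. Building on \cite{Kr}, they obtain $E_6$-local systems from Fano surfaces of cubic threefolds. As they point out, these are not of Shimura type, and motivicity in the Shimura case is conjectural.

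Our construction starts from the following curves (Lemma \ref{cusps} and Proposition \ref{exist}).

\begin{introproposition}\label{curves}
There is an eight-dimensional family of pairs $(A,B)$, dominating $\mathcal A_2$, where $(A,\theta)$ is a principally polarized abelian surface and $B\subset A$ is an irreducible curve of class $6\theta$ with the following properties. The singularities of $B$ are fifteen ordinary cusps, and its Gauss map has degree $27$ and monodromy group $W(E_6)$.
\end{introproposition}

\textbf{Convolution.} Let $a:Y\to A$ be the minimal resolution of a cyclic cover of degree $6$ branched along $B$. The two faithful characters of $\mu_6$ cut out complex conjugate perverse sheaves $P_1,P_5$ in $Ra_*\CC[2]$. Convolution attaches to each of them a reductive group with a faithful representation (Section \ref{conv}).

\begin{maintheorem}\label{tannaka}
Let $(A,B)$ be as in Proposition \ref{curves}, with $A$ simple. The Tannaka group of $P_1$ is the simply connected group $E_6$, in a representation of dimension $27$.
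\end{maintheorem}

The proof is in Section \ref{cubicsec}. The main point is to find a cubic invariant. Each fibre of the Gauss map of $B$ contains $45$ triples of points with sum zero, and these triples sweep out a curve $\Gamma$. The fibre over $0$ of the sum map $Y^3\to A$ has non-rational singularities along $\Gamma$. We show that the adjoint conditions they impose are dependent, because a certain line bundle on $\Gamma$ is exactly the canonical bundle. This produces an extra cohomology class, as in Zariski's theory of cyclic multiple planes \cite{Za}.

Pulling back $Y$ by isogenies gives our main result.

\begin{maintheorem}\label{vhs}
For every large prime $p$ there are a smooth connected variety $S$ of dimension $8$, a smooth projective family of surfaces $f:\mathcal Y\to S$ with an action of $\mathbb Z/6p$, and an eigenspace $\VV\subset R^2f_*\CC$ such that:
\begin{enumerate}
\item the Hodge numbers of $\VV$ are $(1,16,10)$, and those of every Galois conjugate are $(1,16,10)$ or $(10,16,1)$;
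\item the period map of $\VV$ has rank $8$ at a general point;
\item the connected algebraic monodromy group of $\VV$ is $E_6$.
\end{enumerate}
\end{maintheorem}

The period map takes values in $D$, so its image has half the dimension of $D$. Since (1) controls all conjugates, it also gives a map to a Shimura variety.

\begin{maintheorem}\label{shimura}
For infinitely many $k$ there is a connected Shimura variety uniformized by $D^k$ that contains a Hodge generic subvariety of dimension $8$ of geometric origin. More precisely, this subvariety is dominated by the base $S$ of a family as in Theorem \ref{vhs}, and the adjoint variation pulls back to a direct summand of $\End(R^2f_*\mathbb Q)$.
\end{maintheorem}

\textbf{Special covers.} We recover $(A,B)$ from the Gauss map, which is a cover of $\PP^1$ with $16$ branch points. The surface $A$ is its Prym--Tyurin variety in the sense of Kanev \cite{Ka}. The same construction with $24$ branch points uniformizes $\mathcal A_6$ \cite{ADFIO}. We need a certain rank six bundle on $\PP^1$ to be unbalanced, and we obtain such covers by deforming an explicit example built from the Hesse pencil. The unbalanced splitting says that the cover is given by a pencil of holomorphic one-forms. Pencils of this kind, attached to reflection groups, also occur in Teichm\"uller dynamics \cite{Inv}.

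\begin{remark}
We do not obtain a family over a whole Shimura variety, and we do not show that $k=1$ occurs.
\end{remark}

Section \ref{prelim} recalls convolution and attaches a pair $(A,B)$ to each special cover. Section \ref{cubicsec} proves Theorem \ref{tannaka}. Section \ref{locus} shows that special covers exist. Sections \ref{pf2} and \ref{pf3} prove Theorems \ref{vhs} and \ref{shimura}.

\section{Convolution and some geometry of the 27 lines}\label{prelim}

\subsection{Tannaka groups}\label{conv}

Let $P$ be a perverse sheaf on an abelian variety $A$. We identify characters $\chi$ of $\pi_1(A)$ with rank one local systems. We use the following results.

\begin{itemize}
\item[(T1)] For $\chi$ in a dense Zariski open set, $H^i(A,P\otimes\chi)=0$ for $i\ne0$. If $A$ is simple, there are only finitely many exceptional $\chi$, and perverse sheaves of Euler characteristic zero are shifted local systems. The perverse cohomology sheaves of a convolution of perverse sheaves have Euler characteristic zero in nonzero degrees \cite{KW,Sch}.
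\item[(T2)] Let $P$ be semisimple and $\chi$ non-exceptional. Modulo objects of Euler characteristic zero, $P$ generates a Tannakian category under convolution, with unit $\delta_0$ and fibre functor $H^0(A,-\otimes\chi)$. Its group $G$ is reductive \cite{KW}.
\item[(T3)] The group $G/G^\circ$ is abelian, and its characters correspond to skyscraper sheaves \cite{We}. By Clifford theory, $G^\circ$ therefore acts irreducibly on $H^0(A,P\otimes\chi)$ if $P$ is simple and not isomorphic to a nontrivial translate of itself.
\item[(T4)] If $P$ underlies a pure complex Hodge module and $\chi$ is unitary, the Hodge decomposition of $H^0(A,P\otimes\chi)$ is given by a cocharacter normalizing $G$ \cite[\S1.3, \S2]{KLeM}.
\end{itemize}

\subsection{Special covers}

Let $W=W(E_6)$ act on the $27$ lines of a cubic surface. We recall some classical facts \cite[Ch.~8, 9]{Do}. The action is primitive. The subgroup of index two in $W$ is simple and transitive. The incidence operator $I$ on functions on the lines has eigenvalue $10$ on the constants, and its other eigenvalues are $1$ and $-5$. The $(-5)$-eigenspace is the reflection representation $\ft$. It consists of the functions whose sum over each tritangent triple is zero.

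A root $\beta\in\ft$ takes the values $\pm1$ on a double-six and $0$ elsewhere. Its reflection $s_\beta$ exchanges six pairs of skew lines. Every involution of $W$ is a product of $r$ reflections in orthogonal roots. Here $r\le4$, and for $r=1,2,3,4$ the involution moves $12,20,24,24$ lines.

Let $\gamma:R\to\PP^1$ be a cover of degree $27$ by a smooth, possibly disconnected curve. Assume that its monodromy lies in $W$ and that its local monodromies are involutions. Let $\TT\subset\gamma_*\OO_R$ be the rank six subsheaf of functions that lie in $\ft$ on each general fibre. Near a branch point $b$ with monodromy $s_{\beta_1}\cdots s_{\beta_r}$, a frame of $\TT$ consists of
\begin{equation}\label{frame}
e_i=\sqrt{t-b}\;\beta_i\qquad(1\le i\le r)
\end{equation}
and $6-r$ constant vectors. Thus $\deg\TT=-\frac12\sum_b r(b)$.

\begin{definition}
The cover $\gamma$ is \emph{special} if its monodromy group is $W$, it has $16$ branch points whose local monodromies are reflections, and
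\[\TT\simeq\OO(-1)^{\oplus5}\oplus\OO(-3).\]
\end{definition}

\subsection{The cuspidal curve}

Let $\gamma$ be special, and put $H=\gamma^*\OO(1)$. We write line bundles on curves additively. The curve $R$ has genus $22$. The incidence correspondence $I\subset R\times R$ is symmetric. It is disjoint from the diagonal, since reflections exchange skew lines. On the Jacobian $JR$ it satisfies $(I-1)(I+5)=0$.

Let $A=(1-I)JR$. Then $\dim A=h^1(\TT)=2$. By Kanev's theorem for correspondences without fixed points \cite{Ka}, the polarization of $JR$ restricts to $6\theta$, with $\theta$ principal. Consider the Abel--Prym map
\[\alpha:R\to A,\qquad \alpha(p)=[\,p-I(p)+\phi\,],\]
where $\phi$ is a suitable divisor class of degree $9$. By Welters' criterion, $\alpha_*[R]=6\theta$ \cite[\S12.2]{BL}. A tritangent triple satisfies $\sum(I(p_i)-p_i)\sim H$. After translating $\alpha$, we may therefore assume
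\begin{equation}\label{sum}
3\phi=H,\qquad \alpha(p_1)+\alpha(p_2)+\alpha(p_3)=0 .
\end{equation}

\begin{lemma}\label{cusps}
The map $\alpha$ is birational onto a curve $B$ of class $6\theta$ with Gauss map $\gamma$. The singularities of $B$ are fifteen ordinary cusps. No nontrivial translation preserves $B$.
\end{lemma}

\begin{proof}
We have $\alpha^*H^0(\Omega^1_A)=H^0(\TT^\vee\otimes\omega_{\PP^1})\subset H^0(\omega_R)$. By the splitting of $\TT$, this space equals $s\cdot\gamma^*H^0(\OO(1))$ for a section $s$ of $K_R-H$. Hence $\gamma$ is the Gauss map of $\alpha$, and $d\alpha$ vanishes on a divisor of degree $42-27=15$. In particular $\gamma$ factors through the normalization of $B$, which is not rational. Since $\gamma$ is primitive, $\alpha$ is birational.

The arithmetic genus of $B$ is $37$, so its total delta invariant is $15$. At a point whose branches have multiplicities $m_1,\dots,m_l$, we have
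\[\delta\ge\binom{\sum m_i}{2}\ge\sum(m_i-1).\]
The right hand sides also add up to $15$. So equality holds at every point, and every singular point is an ordinary cusp. Finally, a translation preserving $B$ induces a deck transformation of $\gamma$, and the deck group is trivial.
\end{proof}

\section{A cubic invariant}\label{cubicsec}

In this section $(A,B)$ comes from a special cover and $A$ is simple.

\subsection{The curve of tritangents}

Let $\Gamma$ be the smooth curve of ordered tritangent triples in the fibres of $\gamma$, with projections $p_1,p_2,p_3:\Gamma\to R$. The map $(p_1,p_2)$ identifies $\Gamma$ with $I$. Indeed, $I$ could be singular only at a pair of distinct ramification points in one fibre. There $R\times_{\PP^1}R$ has two smooth branches, and the incidences in a double-six show that exactly one of them lies in $I$.

\begin{lemma}\label{adj}
For every line bundle $L$ on $A$ of class $\theta$,
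\[\omega_\Gamma\simeq\bigotimes_{i=1}^3p_i^*\big(\omega_R\otimes\alpha^*L^{-1}\big).\]
\end{lemma}

\begin{proof}
By \eqref{sum}, the right hand side does not depend on $L$, so we take $L$ symmetric. Let $\mathcal P=m^*L\otimes(L\boxtimes L)^{-1}$, where $m$ is the addition on $A$.

For $x\in A\subset JR$ we have $\alpha^*(t_x^*L\otimes L^{-1})=-x$. To see this, let $\iota:A\to JR$ be the inclusion and $N=1-I:JR\to A$, and let $\varphi_\theta,\varphi_{JR}$ denote the polarizations. Symmetry of $I$ gives $\varphi_{JR}\iota N=\hat N\hat\iota\varphi_{JR}$. Composing with $\iota$ and dividing by $6$ gives $\hat N\varphi_\theta=\varphi_{JR}\iota$. The claim follows because pullback by the Abel--Jacobi map is $-\varphi_{JR}^{-1}$ \cite[\S11.3]{BL}.

A subscript $i$ will denote pullback from the $i$-th factor. The seesaw principle now gives
\[(\alpha\times\alpha)^*\mathcal P=I-\Delta-\phi_1-\phi_2 .\]
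Restricting to the diagonal $\Delta$, we get $2\alpha^*L=K_R-2\phi$. Next restrict to $\Gamma=I$, and write $L_i=p_i^*\alpha^*L$ and $K_i=p_i^*K_R$. By \eqref{sum} and adjunction,
\[L_3-L_1-L_2=K_\Gamma-K_1-K_2-\phi_1-\phi_2 .\]
Adding $2L_1+2L_2$ and using $3\phi=H$ yields
\begin{equation}\label{Lsum}
L_1+L_2+L_3=K_\Gamma-2H .
\end{equation}
A reflection moves either none or exactly two lines of a tritangent triple, since a root sums to zero on it. Comparing ramification divisors gives $\sum(K_i+2H)=2(K_\Gamma+2H)$. Thus $\sum K_i=2K_\Gamma-2H$, and we subtract \eqref{Lsum}.
\end{proof}

\subsection{The cyclic cover}

Choose $L$ with $L^6=\OO(B)$, and let $a:Y\to A$ be the minimal resolution of the corresponding cyclic cover. Over a cusp the cover has equation $w^6=x^2+y^3$. Its exceptional curve is a smooth elliptic curve, and $\mu_6$ acts on its $H^1$ by the two faithful characters.

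The eigenspace decomposition of $Ra_*\omega_Y$ is $\bigoplus_{j=0}^5L^j\otimes\mathcal J(\frac j6B)$, where $\mathcal J$ is the multiplier ideal \cite[\S3]{EV}. The summands for $j=1$ and $j=5$ are
\[L\qquad\text{and}\qquad F=L^5\otimes\mathcal I ,\]
where $\mathcal I$ is the ideal of the fifteen cusps. Let $P_1$ and $P_5$ be the corresponding summands of $Ra_*\CC[2]$. The classes of the exceptional curves are invariant, so $P_1$ and $P_5$ are intersection complexes of rank one local systems. Put $V_\chi=H^0(A,P_1\otimes\chi)$.

\begin{lemma}\label{hodge}
If $\chi$ is a non-exceptional torsion character, then $V_\chi$ has Hodge numbers $(1,16,10)$.
\end{lemma}

\begin{proof}
The topological Euler characteristic of $A\setminus B$ is $42$. The smooth points of $B$ contribute nothing to a faithful eigenspace, and each cusp contributes $-1$. Thus $\dim V_\chi=27$. The numbers $h^{2,0}$ and $h^{0,2}$ are the holomorphic Euler characteristics of $L$ and $F$, namely $1$ and $25-15$.
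\end{proof}

\begin{proposition}\label{cubic}
The skyscraper sheaf $\delta_0$ is a direct summand of $P_5*P_5*P_5$.
\end{proposition}

\begin{proof}
Let $\sigma:X=Y^3\to A$ be the sum map, with fibres $X_x$. Let $A_0\subset A^3$ be the kernel of the addition, and $\rho:X_0\to A_0$ the natural map. In any fibre of $\sigma$, the points with a coordinate on an exceptional curve form a set of dimension at most $3$. So $\sigma$ is flat, and every component of $X_0$ dominates $A_0$.

A point $(y_1,y_2,y_3)$ is critical for $\sigma$ exactly when the pullback of some nonzero $\xi\in H^0(\Omega_A^1)$ vanishes at each $y_i$. For fixed $\xi$, this forces $a(y_i)$ to be a cusp or one of the finitely many points where $\xi$ is conormal to $B$. Hence $\rho(\mathrm{Sing}\,X_0)$ has dimension at most $1$, and $X_0$ is reduced. Let $\pi:\tilde X_0\to X_0$ be a $\mu_6^3$-equivariant resolution that is an isomorphism over the smooth locus. A superscript $\epsilon$ denotes the eigenspace corresponding to $P_5^{\boxtimes3}$.

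\emph{Step 1. The trace map $H^1(\omega_{\tilde X_0})\to H^1(\omega_{X_0})$ is surjective, and $h^2(\omega_{X_0})^\epsilon=h^{4,2}(X_x)^\epsilon$ for general $x$.}

By \cite{Ko}, $R\sigma_*\omega_X$ is the direct sum of its shifted cohomology sheaves. Since $A$ is simple, each of these is the sum of an M-regular sheaf and of torsion line bundles \cite[Th.~A]{PPS}. For general $\eta\in\mathrm{Pic}^0A$ and $i>0$, the K\"unneth formula and generic vanishing give $H^i(\omega_X\otimes\sigma^*\eta)=0$. A nonzero M-regular sheaf has sections after every twist. Therefore $R^i\sigma_*\omega_X$ is a sum of torsion line bundles for $i>0$. By base change its fibre at $0$ is $H^i(\omega_{X_0})$. This proves the second assertion.

Let $X'$ be the base change of $X$ by an isogeny trivializing these line bundles. By relative duality, the restriction $H^3(\OO_{X'})\to H^3(\OO_{X_0})$ is surjective. Take a class in $H^3(\OO_{X_0})$ that vanishes on $\tilde X_0$, and lift it to $H^{0,3}(X')\subset H^3(X',\CC)$. The lift pulls back to zero in $H^3(\tilde X_0,\CC)$. By \cite[8.2.7]{De74} it already vanishes in $H^3(X_0,\CC)$, hence in $H^3(\OO_{X_0})$. So $H^3(\OO_{X_0})\to H^3(\OO_{\tilde X_0})$ is injective. The first assertion is the Serre dual statement.

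\emph{Step 2. We have $h^2(\omega_{\tilde X_0})^\epsilon>h^2(\omega_{X_0})^\epsilon$.}

By Grauert--Riemenschneider vanishing, $\mathcal G=(R(\rho\pi)_*\omega_{\tilde X_0})^\epsilon$ is a sheaf. The trace map gives a triangle
\[\mathcal G\to(R\rho_*\omega_{X_0})^\epsilon=F^{\boxtimes3}\otimes^{\mathbf L}\OO_{A_0}\to\mathcal K\xrightarrow{+1}.\]
The complex $\mathcal K$ lies in degrees $\le0$, and its support has dimension at most $1$. So $H^2(\mathcal K)=0$ and $H^1(\mathcal K)=H^1(\mathcal H^0\mathcal K)$. By Step 1, it suffices to show that the last group is nonzero.

Since $\mathcal I$ is the adjoint ideal of $B$, there is a residue map $F\to\alpha_*(\omega_R\otimes\alpha^*L^{-1})$. Let $\nu=(\alpha p_i)_i:\Gamma\to A_0$. This map is birational onto its image. By Lemma \ref{adj}, we obtain a map
\[F^{\boxtimes3}\otimes\OO_{A_0}\to\nu_*\omega_\Gamma\]
whose cokernel has finite support. We claim that it kills $\mathcal G$. This can be checked in the local ring $(\OO,\mathfrak m)$ of $A_0$ at the generic point of $\nu(\Gamma)$.

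Let $f_i$ be a local equation of $B$ on the $i$-th factor. There $X_0$ is given by $w_i^6=f_i$. A top-degree form extends to $\tilde X_0$ exactly when it is square integrable, so $\mathcal G$ is given by the multiplier ideal of $(f_1f_2f_3)^{5/6}$. Complete $f_1,f_2$ to a regular system of parameters $f_1,f_2,z$. The three tangent lines to $B$ are parallel along $\Gamma$, so $f_3\in(f_1,f_2)+\mathfrak m^2$. The monomial valuation $v$ with weights $(2,2,1)$ has log discrepancy $5$, and
\[\tfrac56\,v(f_1f_2f_3)\ge5 .\]
Hence the multiplier ideal lies in $\mathfrak m$, which proves the claim. It follows that $H^1(\mathcal H^0\mathcal K)$ surjects onto $H^1(\omega_\Gamma)\ne0$.

\emph{Step 3. Conclusion.}

The spaces $X_0$ and $\tilde X_0$ differ only along subsets of dimension at most $3$. So $\mathrm{gr}_F^4H^6(X_0)=H^{4,2}(\tilde X_0)$. By Steps 1 and 2, the dimension of $\mathrm{gr}^4_F$ of
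\[H^6(X_x)^\epsilon=\mathcal H^0(P_5^{*3})_x\]
is larger at $x=0$ than at a general point.

Now apply the decomposition theorem for Hodge modules \cite{Sa}. By (T1), the summands of $P_5^{*3}$ in nonzero perverse degree are variations of Hodge structure on $A$, so their stalks have constant Hodge numbers. A simple perverse summand with positive-dimensional support has $\mathcal H^0=0$. The jump must therefore come from a summand $\delta_0$.
\end{proof}

\subsection{Proof of Theorem \ref{tannaka}}

Let $G\subset\mathrm{GL}(V_\chi)$ be the Tannaka group of $P_1$, and let $\fg$ be the derived algebra of its Lie algebra. By Lemma \ref{cusps} and (T3), $\fg$ acts irreducibly. By (T4), the Hodge grading is then given by an element of $\CC\oplus\fg$.

The Hodge polynomial $1+16y+10y^2$ is primitive and irreducible over $\mathbb Z$. So $V_\chi$ is not a nontrivial tensor product, and $\fg$ is simple. The polynomial is not palindromic, so $V_\chi$ is not self-dual. Only the types $A_n$, $D_{2n+1}$ and $E_6$ have representations that are not self-dual. In dimension $27$, Weyl's formula leaves only $\mathfrak{sl}_{27}$ and $\mathfrak e_6$, since the $27$-dimensional representation of $\mathfrak{sl}_3$ is self-dual.

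By Proposition \ref{cubic} and complex conjugation, $G$ fixes a nonzero vector of $V_\chi^{\otimes3}$. This excludes $\mathfrak{sl}_{27}$. So $E_6\subset G\subset\CC^\times E_6$. The scalars in $G$ lie in $\mu_3\subset E_6$, and hence $G=E_6$. \qed

\section{The locus of special covers}\label{locus}

\subsection{An example from the Hesse pencil}

Let $E_t=x^3+y^3+z^3-3t\,xyz$. The singular members of this pencil are four triangles, permuted transitively by the Hesse group, and the base points are the flexes of the smooth members \cite{AD}. The tangent at $u=(x:y:z)$ to the member through $u$ meets it again at
\[\tau(u)=\big(x(y^3-z^3):y(z^3-x^3):z(x^3-y^3)\big).\]
On a smooth member, $\tau$ is multiplication by $-2$. Fix a general linear form $\ell=\ell_1x+\ell_2y+\ell_3z$, denote its zero locus also by $\ell$, and fix a general $t_0\in\CC$. Let $Q$ be the quartic curve $\ell\circ\tau=0$. It avoids the base points, so $t:Q\to\PP^1$ has degree $12$.

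The triple cover $t:\ell\to\PP^1$ has four simple branch points, at which the member is smooth and tangent to $\ell$. Over the smooth members, $\tau:Q\to\ell$ is \'etale of degree $4$. On the line $x=0$ the equation of $Q$ is $yz(\ell_2z^2-\ell_3y^2)$. By symmetry, the fibre of $Q$ over each triangle consists of six simple points and three double points, and $Q$ is smooth there. Thus $Q$ is smooth, hence irreducible. The four points where $\ell$ is tangent to a member lie on $Q$. By B\'ezout's theorem they form the transversal intersection $Q\cap\ell$, and $t:Q\to\PP^1$ is unramified at them.

For a function $g\in\CC(t)^\times$ to be chosen, consider the cubic surfaces
\[\Sigma_t:\quad w^2\ell=g(t)E_t ,\]
which are smooth for general $t$. Three lines of $\Sigma_t$ lie in the plane $\ell=0$ and pass through the point $o=(0:0:0:1)$. For each $u\in Q\cap E_t$, on the tangent line to $E_t$ at $u$ we have $gE_t=\ell m^2$, with $m$ linear and $m(u)=0$. This gives two lines $w=\pm m$, and accounts for the other $24$ lines. So the curve of lines is $R_0=\tilde Q\sqcup\ell$, where $\tilde Q\to Q$ has degree two.

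Let $\eta_t=dx/\partial_yE_t$ be the Poincar\'e residue on $E_t$, in the chart $z=1$. For a linear form $n(x,y,z)$, define a function $f_n$ on $R_0$. It is zero on $\ell$, and on the line $w=m$ above $u$ its value is
\[f_n=\mathrm{Res}_u\Big(\frac nm\,\eta_t\Big).\]
This depends only on the restriction of $m$ to the tangent line.

The function $f_n$ lies in $\ft$ on each general fibre. Indeed, a tritangent plane through $o$ is either $\ell=0$, or contains one line through $o$ and a pair $w=\pm m$. Any other tritangent plane has an equation $w=m(x,y,z)$. Its three lines lie above the three zeros of $m$ on $E_t$, and the sum vanishes by the residue theorem.

Let $\partial$ be the tangent vector at $u$ dual to $\eta_t$. Then $f_n=n(u)/dm(\partial)$ and $gE_t''(\partial,\partial)=2\ell(u)\,dm(\partial)^2$. On the curve, $E_t''(\partial,\partial)$ is a constant multiple of the Hessian determinant of $E_t$. It therefore equals $2c(t)\,xyz$ for some $c\in\CC(t)^\times$. We choose $g=1/(c\cdot(t-t_0))$ and obtain
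\begin{equation}\label{square}
f_n^2=(t-t_0)\frac{n^2\ell}{xyz}=\frac{n^2\,\ell\,E_{t_0}}{3(xyz)^2}.
\end{equation}
Hence $\tilde Q\to Q$ is branched exactly at $Q\cap\ell$ and $Q\cap E_{t_0}$. In particular $\tilde Q$ is connected. The cover $R_0\to\PP^1$ has nine branch points:
\begin{itemize}
\item At each of the four triangles, the monodromy is an involution moving $12$ lines. So $r=1$.
\item At each of the four members tangent to $\ell$, it is an involution moving $16+2+2$ lines. So $r=2$.
\item At $t_0$ it is $w\mapsto-w$. An even function in $\ft$ is determined by its values on the three lines through $o$, which sum to zero. So the fixed space has dimension at most $2$, and $r=4$.
\end{itemize}

\begin{lemma}\label{example}
For this cover, $\TT\simeq\OO(-1)^{\oplus5}\oplus\OO(-3)$. None of the sixteen vectors $e_i$ of \eqref{frame} is the value of a global section of $\TT(1)$ at its branch point.
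\end{lemma}

\begin{proof}
We have $\deg\TT=-8$. Decompose $\TT$ into even and odd parts under $w\mapsto-w$. The even part is the trace zero part of $t_*\OO_\ell$, which is $\OO(-1)^{\oplus2}$. The odd part has no sections, since $\tilde Q$ is connected. By \eqref{square}, the $f_n$ give a three-dimensional space of odd sections of $\TT(1)$. This determines the splitting, and shows that the $f_n$ are all the odd sections.

Suppose that a section has value $e_i$ at $b$, and let $f_n$ be its odd part. If $b\ne t_0$, then $f_n$ vanishes at all points above $b$. By \eqref{square}, $n$ vanishes at seven or more points of $Q$. If $b=t_0$, then $\beta_i$ is an odd function vanishing on twelve of the $24$ lines, so $n$ vanishes at six points of $Q$. In both cases $n=0$, because $Q$ is an irreducible quartic. So $\beta_i$ is even. It is then orthogonal to the four orthogonal roots attached to $t_0$, which is impossible.
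\end{proof}

\subsection{Separating the branch points}

\begin{proposition}\label{exist}
The space of special covers modulo $\mathrm{PGL}_2$ has an irreducible component of dimension $8$ that dominates $\mathcal A_2$.
\end{proposition}

\begin{proof}
Change the coordinate $t$ so that $\infty$ is not a branch point of $R_0$. Replace each branch point with monodromy $s_{\beta_1}\cdots s_{\beta_r}$ by $r$ nearby points with monodromies $s_{\beta_1},\dots,s_{\beta_r}$. We obtain sixteen points $b_1,\dots,b_{16}$, varying in a polydisc $U$. The frames $\sqrt{t-b_i}\,\beta_i$ define a vector bundle $\TT$ on $\PP^1\times U$.

At the centre of $U$, Serre duality gives
\[H^1(\End\TT)^\vee=H^0(\End\TT\otimes\omega_{\PP^1})=H^0(\TT(1))\otimes q\simeq\CC^5,\]
where $q:\TT\to\OO(-3)$ is the projection. We have $\partial e_i/\partial b_i=-e_i/(2(t-b_i))$. So the transpose of the Kodaira--Spencer map is, up to a constant,
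\begin{equation}\label{KS}
h\longmapsto\sum_i q(e_i)\,h_i\,db_i ,
\end{equation}
where $h_i$ is the coefficient of $e_i$ in $h(b_i)$. By Lemma \ref{example}, all $q(e_i)$ are nonzero.

Suppose there is a point $b$ such that $h_i=0$ whenever $b_i\ne b$. We claim that $h=0$. View $h$ as a function on $R_0$ that is $O(t)$ at infinity. Then $(t-b)\,dh/dt-h$ is bounded at all branch points and at infinity. It is a section of $\TT$, hence zero. So $h/(t-b)$ is locally constant. It is again a section of $\TT$, which proves the claim.

Thus \eqref{KS} is injective, and its image contains no form $db_i-db_j$ with $i\neq j$ and $b_i=b_j$. The map from $U$ to the versal deformation space of $\TT$ is therefore a submersion near the centre. Its central fibre is smooth of dimension $11$ and lies in no diagonal $b_i=b_j$. A general point of this fibre gives a cover with sixteen distinct branch points and the required splitting.

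The monodromy group of this cover is generated by reflections and contains that of $R_0$. So it has no invariants in $\ft$, and it has an orbit of at least $24$ lines. The proper reflection subgroups of rank six have types $A_5+A_1$ and $3A_2$, with orbits of sizes $15,12$ and $9,9,9$. Hence the group is $W$. The splitting condition is algebraic, so the space of special covers has a component of dimension at least $11-3=8$.

It remains to show that its fibres over $\mathcal A_2$ have dimension at most $5$. Consider a first order deformation with $A$ fixed, normalized by \eqref{sum}. Pairing the derivative of $\alpha$ with the conormal direction gives a section $h\in H^0(R,H)$. Differentiating \eqref{sum} shows that $h\in H^0(\TT(1))$, a space of dimension $5$. If $h=0$, then $B$ does not move to first order. Since $B$ determines $\gamma$, the bound follows by generic smoothness.
\end{proof}

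Together with Lemma \ref{cusps}, this proves Proposition \ref{curves}.

\section{Proof of Theorem \ref{vhs}}\label{pf2}

Choose a smooth connected variety $S_0$, \'etale over the component of Proposition \ref{exist}, over which $A$, $B$, $L$, $Y$ and a level three structure exist in families. Let $s\in S_0$ be very general. Then $A=A_s$ is simple.

A character $\chi$ of $\pi_1(A)$ of prime order $p>3$ defines an isogeny of degree $p$ onto $A$. It extends over a connected finite \'etale cover $S\to S_0$. Let $\mathcal Y\to S$ be the pullback of the family of surfaces $Y$ by this isogeny, and let $\VV$ be the eigenspace with fibre $V_\chi$.

We will require $\chi$ to avoid a closed nowhere dense subset of the compact torus of unitary characters. This is possible for every large $p$. For large $p$, no character of order $p$ is exceptional. The Galois conjugates of $\VV$ have fibres $V_{\chi^m}$ and $\overline{V_{\chi^m}}$ with $0<m<p$, so (1) follows from Lemma \ref{hodge}.

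\subsection{The period map}

\begin{lemma}\label{van}
For a general translate $C$ of the theta divisor,
\[H^0\big(C,\,T_A(-\log B)(C)|_C\big)=0.\]
\end{lemma}

\begin{proof}
The sheaf $T_A(-\log B)$ is reflexive, hence locally free. By semicontinuity, it suffices to treat a general translate $C$ through a fixed cusp $c$. These translates form a one-parameter family, and at most two of them pass through any other point.

Let $c'\in C$ be the hyperelliptic conjugate of $c$. The envelope of the family is the locus of the points $c'$. It is dominated by a curve of genus $2$, so it is different from $B$. Hence $c'\notin B$ for general $C$. Moreover $C$ meets $B$ with multiplicity two at $c$, and transversally at ten moving points.

A nonzero section gives a nonzero element $v\in T_0A\otimes H^0(\omega_C)$. Logarithmic vector fields vanish at $c$, so $v=\partial\otimes\omega$, where $\omega$ has divisor $c+c'$. Then $\partial$ is tangent to $B$ at the ten points, so they lie in one fibre of $\gamma$. A general fibre of $\gamma$ contains at least one, and at most $\lfloor2\cdot27/10\rfloor=5$, of these sets of ten points. They are permuted by $W$. The simple subgroup of index two fixes each of them, which contradicts its transitivity on the $27$ lines.
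\end{proof}

Let $A^\circ$ be the complement of the cusps. Since $(A,B)$ determines $\gamma$ and $s$ is general, no nonzero vector of $T_sS$ induces a trivial deformation of $(A,B)$. A trivialization over $A^\circ$ would extend to $A$ by Hartogs' theorem. So the Kodaira--Spencer map
\[T_sS\to H^1(A^\circ,T_A(-\log B))\]
is injective.

Let $\eta$ be the line bundle attached to $\chi$. The line $V_\chi^{2,0}$ is spanned by the section of $L\otimes\eta$, whose divisor is a theta translate $C$. On $A^\circ$, the corresponding eigensheaf of one-forms is
\[\Omega^1_A(\log B)\otimes L^{-5}\otimes\eta=T_A(-\log B)(C)\]
by \cite[3.16]{EV}. After restriction to $A^\circ$, the derivative of the period map on $V_\chi^{2,0}$ is thus the composite
\[T_sS\to H^1(A^\circ,T_A(-\log B))\to H^1(A^\circ,T_A(-\log B)(C)).\]
Choose $\chi$ so that $C$ avoids the cusps and satisfies Lemma \ref{van}. Then the second map is injective too. This proves (2).

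\subsection{The monodromy group}

Over a dense open subset of $S$, the images of the maps
\[H^0_{\{0\}}(A,P_1^{*3}\otimes\chi)\to V_\chi^{\otimes3}\]
form a local subsystem of $\VV^{\otimes3}$. At $s$, its fibre is the line of invariants of the Tannaka group $G=E_6$. So the monodromy lies in the stabilizer $\CC^\times G$ of this line. The connected monodromy group is semisimple \cite[4.2.9]{De71}, and hence lies in $G$.

For the reverse inclusion we use an argument of Lawrence and Sawin \cite{LS}; see also \cite{JKLM}. We include it because those papers treat constant sheaves on subvarieties.

\begin{lemma}\label{inv}
Let $A'$ be an abelian variety, $Z$ a smooth connected curve, and $\mathcal M[1]$ a perverse sheaf on $A'\times Z$. For general $z\in Z$ there is a perverse subsheaf $N\subset\mathcal M_z$ with the following property. For $\chi$ in a dense Zariski open set, the monodromy invariants in $H^0(A',\mathcal M_z\otimes\chi)$ are $H^0(A',N\otimes\chi)$.
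\end{lemma}

\begin{proof}
Shrink $Z$ so that $\mathcal M$ is topologically locally constant over $Z$. Let $\mathrm{pr}$ be the projection to $A'$, and put $N={}^pH^0(R\mathrm{pr}_*\mathcal M)$. The adjunction map $\mathrm{pr}^*N[1]\to\mathcal M[1]$ is injective \cite[4.2.6]{BBD}, so $N\subset\mathcal M_z$ for general $z$. Apply (T1) to $\mathcal M_z$ and to the perverse cohomology sheaves of $R\mathrm{pr}_*\mathcal M$. For general $\chi$, both spaces in the statement then equal $H^0(A'\times Z,\mathcal M\otimes\chi)$.
\end{proof}

Take a smooth connected curve $Z\subset S_0$ through $s$ along which $A$ is constant. It lifts to $S$. After moving $s$ to a very general point of $Z$, let $\Pi=\pi_1(Z,s)$. Apply Lemma \ref{inv} to the perverse part of the fibrewise convolution $P_1*P_1^\vee*P_1*P_1^\vee$, where $P_1^\vee$ is the Tannakian dual. For general $\chi$, it shows that the commutant of $\Pi$ in $\End(\End V_\chi)$ is stable under $G$.

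The subspace $\fg=\mathfrak e_6\subset\End V_\chi$ is a direct summand for $\CC^\times G$. So the commutant $\mathcal C$ of $\Pi$ in $\End\fg$ is also stable under $G$. For torsion $\chi$ it is a semisimple algebra. The connected group $G$ fixes its centre and acts irreducibly on $\fg$, so $\mathcal C$ is simple. This gives a factorization $\fg=U_1\otimes U_2$ as a representation of the simply connected group $G$, with $\mathcal C=\End U_1$. Nontrivial representations of $G$ have dimension at least $27$. Hence $\mathcal C=\CC$ or $\mathcal C=\End\fg$.

Let $\mathfrak h\subset\fg$ be the Lie algebra of the Zariski closure of the image of $\Pi$. It is nonzero, because the period map is not constant on $Z$ by (2). So $\mathcal C\ne\End\fg$, and $\Pi$ acts irreducibly on $\fg$. Since $\mathfrak h$ is stable under $\Pi$, we get $\mathfrak h=\fg$. This proves (3). \qed

\section{Proof of Theorem \ref{shimura}}\label{pf3}

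The sum of the Galois conjugates of $\VV$ is the complexification of a rational subvariation $\mathbb H\subset R^2f_*\mathbb Q$. Let $\mathbf G$ be its generic Mumford--Tate group. It commutes with $\mathbb Z/6p$, and it contains the connected monodromy group as a normal subgroup \cite{An}. So $\mathbf G_\CC$ acts on each conjugate of $\VV$ through a group between $E_6$ and $\CC^\times E_6$. It follows that $\mathrm{Lie}\,\mathbf G^{\mathrm{ad}}_\CC\simeq\mathfrak e_6^{\oplus k}$ for some $k\ge1$.

Let $\mu$ be the component of the Hodge cocharacter in one of these factors. By Theorem \ref{vhs}(1), it acts on a $27$-dimensional representation with eigenvalues $\frac43,\frac13,-\frac23$, of multiplicities $1,16,10$. So $\mathrm{tr}\,\mu^2=8$, whereas $\mathrm{tr}\,(\beta^\vee)^2=12$ for a coroot. With roots of squared length $2$, this gives $|\mu|^2=\frac43$. For every root $\beta$, the integer $\langle\beta,\mu\rangle$ therefore satisfies
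\[|\langle\beta,\mu\rangle|\le\sqrt{8/3}<2 .\]
Thus the adjoint Hodge structure has types $(-1,1),(0,0),(1,-1)$, and it is nontrivial on every factor. It is polarizable, so we obtain a Shimura datum for $\mathbf G^{\mathrm{ad}}$ with domain $D^k$.

After replacing $S$ by a finite \'etale cover, we get a period map from $S$ to a connected Shimura variety of torsion-free level. It is algebraic \cite{Bo}. Its image is Hodge generic by the definition of $\mathbf G$, and has dimension $8$ by Theorem \ref{vhs}(2). The adjoint variation pulls back to a direct summand of $\End\mathbb H$.

It remains to show that $k$ can be made arbitrarily large. The simple summands of $P_1*P_1^\vee$ with nonzero Euler characteristic have Euler characteristics $1$, $78$ and $650$, and external products of simple perverse sheaves are simple. Apply Lemma \ref{inv} on $A\times A$. For general $(\chi,\chi')$, the space of $\Pi$-invariants in $\End V_\chi\otimes\End V_{\chi'}$ has dimension $1$ or at least $78$. For general torsion characters this dimension is at most $3$, since the image of $\Pi$ is dense in $E_6^{\mathrm{ad}}$ on each factor. So it equals $1$, and the two representations are not isomorphic.

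Hence, for some $g\in\Pi$, the rational function
\[\psi(\chi)=\mathrm{tr}(g\mid\End V_\chi)\]
on the character torus is not constant. Fix an integer $k_0$. The functions $\psi(\chi),\psi(\chi^2),\dots,\psi(\chi^{k_0})$ are pairwise distinct, as one sees by comparing their degrees on a one-parameter subgroup where $\psi$ is not constant. For large $p$, we can choose $\chi$ as in Section \ref{pf2} so that their values at $\chi$ are pairwise distinct.

For $1\le m<m'\le k_0$, the homomorphisms $\Pi\to E_6^{\mathrm{ad}}$ attached to $\chi^m$ and $\chi^{m'}$ then do not differ by an automorphism. By Goursat's lemma, their joint image is dense in $E_6^{\mathrm{ad}}\times E_6^{\mathrm{ad}}$. So they correspond to different simple factors of $\mathbf G^{\mathrm{ad}}_\CC$, and $k\ge k_0$. \qed

\end{document}
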